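# Embedded minimal surfaces from slit domains: Prescribed genus with an even number of ends

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A complete embedded minimal surface of finite total curvature in $\mathbb R^3$ has two topological invariants, its genus $g$ and the number $k$ of its ends. A basic problem of the theory is to find the pairs $(g,k)$ that occur. The plane is the only such surface with one end, the catenoid is the only one with two ends [Sch], and there are no others of genus zero [LR]. For $k\ge3$, Hoffman and Meeks conjectured that a surface exists if and only if $k\le g+2$; see [MPR, Conjecture 1.1]. Meeks, Pérez and Ros [MPR] proved that $k$ is bounded in terms of $g$. This paper concerns the existence part of the conjecture. We prove it for every even number of ends (Theorem 4):

*For every even $k\ge4$ and every $g\ge k-2$, there is a complete embedded minimal surface of finite total curvature in $\mathbb R^3$ with genus $g$ and $k$ ends.*

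The case of odd $k\ge5$ is not settled here.

With three ends, every positive genus occurs by the work of Costa [Cos] and of Hoffman and Meeks [HM]. Wohlgemuth [Woh] constructed surfaces with four ends and dihedral symmetry, the simplest of genus two. Kapouleas [Kap] obtained any number of ends by desingularizing coaxial catenoids and planes, but the genus is large and cannot be estimated. Traizet [Tra] obtained examples of explicit genus close to parallel planes joined by small necks. Weber and Wolf [WW] studied candidates with an odd number of ends and left their embeddedness open. The introduction of Bobenko, Hoffmann and Springborn [BHS] points out how hard it is to construct embedded surfaces of a *given* genus. It proposes to start from combinatorial data and let a variational principle produce the geometry.

We carry out such a construction for smooth surfaces, with slit domains in place of circle patterns. The steps are:

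$$
\begin{array}{c}
\text{genus and number of ends}\\ \Downarrow\\
\text{a half-plane whose boundary arcs are assigned to three mirror planes}\\ \Downarrow\\
\text{three positive harmonic functions and their renormalized energy}\\ \Downarrow\\
\text{extremal position of the arcs}\\ \Downarrow\\
\text{minimal disk in an octant}\\ \Downarrow\\
\text{embedded minimal surface}
\end{array}
$$

In the Weierstrass approach [HK], one starts with a conformal map and has to close its periods. Here the periods are closed from the outset, and conformality is the equation for a critical point (Section 3). As with the spherical functional of [BHS], we maximize in some directions and then minimize in the others. An algebraic test function keeps minimizing sequences from degenerating (Section 4). In Section 5 we show that every critical point gives an embedded surface: a point of the disk is determined by its height and its distance from the vertical axis.

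Several ideas come from earlier work. Obtaining conformality by varying the conformal structure goes back to Douglas [Dou]. The reduction to a polygon and the induction on the number of handles appear in [WW], with a different functional. Optimizing over conformal structures, and excluding a loss of topology by inserting a small hole, follows Fraser and Schoen [FS] and, for reflection groups, Karpukhin, Kusner, McGrath and Stern [KKMS]. Those two papers treat compact surfaces and eigenvalues. The proofs below use none of these results, only classical function theory and potential theory [Ran].

## 2. Colored polygons

Let $\mathbb H$ be the upper half-plane and $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$. Real functions are extended to the lower half-plane by $u(\bar z)=u(z)$ unless we say otherwise. For a harmonic function $u=\operatorname{Re}\Phi$ we write $\partial u=\Phi'$.

A *slit set* is a nonempty union $A\ne\widehat{\mathbb R}$ of finitely many disjoint closed arcs of $\widehat{\mathbb R}$, none of which is a point. We consider harmonic functions on $\widehat{\mathbb C}\setminus A$ that vanish on $A$, except for poles at endpoints. On $\mathbb H$, they satisfy the Dirichlet condition on $A$ and the Neumann condition on the rest of the boundary.

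At an endpoint $e$ of $A$, let $t=\sqrt{\pm(z-e)}$, or $t=(\pm z)^{-1/2}$ if $e=\infty$. The sign and the branch are chosen so that $t>0$ on the side of $e$ that is not in $A$. Our functions have expansions with real coefficients,
$$
u=\operatorname{Re}\big(\alpha t^{-1}+\beta t+\beta' t^3+\dots\big).\tag{1}
$$
We call $\alpha$ the *weight* of $u$ at $e$ and write $\beta=\beta_e(u)$. If $u$ is positive and $\alpha=0$, then $\beta_e(u)>0$ by the Hopf lemma.

Let $U^A_e$ be the function with weight $1$ at $e$ and no other pole. It is positive. Define
$$
M^A_{ef}=\beta_f(U^A_e).
$$
For a slit set $K\subset\mathbb R$, let $\Gamma_K=\log|z|-\log\operatorname{cap}K+o(1)$ be the Green function with pole at $\infty$. Here $\operatorname{cap}$ is the logarithmic capacity. The following proposition is proved in the Appendix.

**Proposition 1.**

*(i) The matrix $M^A$ is symmetric, and $M^A_{ef}>0$ for $e\neq f$. If $A\subsetneq A'$ and $e,f$ are endpoints of both sets, possibly with $e=f$, then $M^{A'}_{ef}<M^A_{ef}$.*

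*(ii) Let the endpoints of slit sets $A_\nu$ converge, and let $A$ be the limit of $A_\nu$ with its isolated points removed. Suppose that $e_\nu\to e$ and $f_\nu\to f$ are endpoints, that no other endpoints converge to $e$ or $f$, and that an endpoint with limit $e=\infty$ or $f=\infty$ stays at $\infty$. Then $M^{A_\nu}_{e_\nu f_\nu}\to M^A_{ef}$. For uniformly bounded slit sets, the capacity is continuous under such limits.*

*(iii) $M^A$ and $\operatorname{cap}K$ depend smoothly on the finite endpoints $p$. For $u=\sum\alpha_eU_e^A$ with fixed weights,*
$$
\frac{\partial}{\partial p}\,\alpha^TM^A\alpha=-2\operatorname{Res}_p(\partial u)^2,\qquad
\frac{\partial}{\partial p}\log\operatorname{cap}K=\operatorname{Res}_p(\partial\Gamma_K)^2 .
$$

*(iv) Let $e',e,f,f'$ be four distinct consecutive endpoints, with the arc $[e,f]$ contained in $A$. Then*
$$
M^A_{ef}\ge\frac1{2|e-f|}\sqrt{\frac{|e-e'|\,|f-f'|}{|f-e'|\,|e-f'|}} .
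$$
*Factors that contain $\infty$ are omitted.*

*(v) Let $0\notin A$ and $0\notin K$. There is a $c>0$ such that, for small $\varepsilon>0$,*
$$
M_{ee}^{A\cup[0,\varepsilon]}\le M^A_{ee}-\frac c{|\log\varepsilon|},\qquad
\operatorname{cap}(K\cup[0,\varepsilon])\ge\operatorname{cap}K+\frac c{|\log\varepsilon|}.
$$

**Definition 1.** A *colored polygon* is $\mathbb H$ with $2N\ge2$ marked points of $\widehat{\mathbb R}$, its *vertices*. The arcs between them are labelled alternately as *$x$-edges* and *$y$-edges*. Let $A_x$ and $A_y$ be the unions of the closed edges of each kind. The *form* of the polygon is
$$
B=M^{A_x}+M^{A_y},\qquad B(\alpha)=\alpha^TB\alpha .
$$

A vector $\alpha$ of weights defines two functions $x=\sum\alpha_eU_e^{A_x}$ and $y=\sum\alpha_eU^{A_y}_e$, and
$$
(B\alpha)_e=\beta_e(x)+\beta_e(y).
$$
Suppose that $z$ is replaced near $e$ by another real analytic coordinate. Then the weights of $x$ and $y$ remain equal, and $\beta_e(x)+\beta_e(y)$ is multiplied by a positive factor. Indeed, $A_x$ and $A_y$ lie on opposite sides of $e$, so the contributions of the weight to the two new coefficients cancel.

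The off-diagonal entries of $B$ are positive. Hence the largest eigenvalue of any principal submatrix $P$ has a positive eigenvector. We use two consequences:

- If $P$ is not negative definite, then $P(\gamma)\ge0$ for some vector $\gamma>0$.
- If all entries of $P\alpha$ are negative for some $\alpha>0$, then $P$ is negative definite.

The next lemma is the source of our lower bounds.

**Lemma 1.** *Let $E$ consist of $N$ of the $2N$ vertices of a colored polygon. Define on $\mathbb H$*
$$
F(z)=\prod_{v\notin E}(z-v)^{1/2}\Big/\prod_{e\in E}(z-e)^{1/2},
$$
*where the products are over finite vertices. Let $\gamma_e=\lim_{z\to e}|tF|$ for $e\in E$, and $\gamma_v=0$ at the other vertices. Then $B(\gamma)\ge0$. If $e,f\in E$ are the endpoints of an edge contained in $A\in\{A_x,A_y\}$, then*
$$
B(\gamma)\ge4M^A_{ef}\,\gamma_e\gamma_f .
$$

*Proof.* After multiplication by a power of $i$, the function $F$ is real on the $y$-edges and imaginary on the $x$-edges. So on $\mathbb H$,
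$$
\operatorname{Re}F=\sum\gamma'_eU^{A_x}_e,\qquad \operatorname{Im}F=\sum\gamma''_eU^{A_y}_e .
$$
At $e\in E$, write $F=\gamma'_et^{-1}+\beta t+\dots$ in the coordinate $t$ of $A_x$. On the adjacent $x$-edge we have $t=\pm i|t|$, with the upper sign if that edge lies to the left of $e$. Hence $\gamma''_e=\mp\gamma'_e$ and $\beta_e(\operatorname{Im}F)=\pm\beta$. Summing over $E$ gives
$$
\gamma'^TM^{A_x}\gamma'+\gamma''^TM^{A_y}\gamma''=0 .
$$
Since $|\gamma'_e|=|\gamma''_e|=\gamma_e$, it follows that
$$
B(\gamma)=\sum_{e\ne f}M^{A_x}_{ef}(\gamma_e\gamma_f-\gamma'_e\gamma'_f)+\sum_{e\neq f}M^{A_y}_{ef}(\gamma_e\gamma_f-\gamma''_e\gamma''_f).
$$
All terms are nonnegative.

If $[e,f]$ is an $x$-edge, then $\operatorname{Im}F$ has no zero on it, so $\gamma_e''\gamma_f''>0$. The signs $\mp$ at $e$ and $f$ are opposite, so $\gamma'_e\gamma'_f<0$. The terms $(e,f)$ and $(f,e)$ of the first sum give the claim. The argument for a $y$-edge is the same. ∎

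## 3. A variational principle

We look for surfaces that are symmetric in the three coordinate planes $x=0$, $y=0$ and $h=0$, where $h$ is the height. The part in one octant will be a colored polygon in which some intervals of one edge are reassigned to the horizontal mirror.

**Definition 2.** Let $m,n\ge1$. An *$(m,n)$-configuration* consists of real numbers
$$
v_m<\dots<v_1<0<c_1<\dots<c_n<e_1<\dots<e_m .
$$
We put $v_0=c_0=e_0=0$. Its colored polygon has the $2m+2$ vertices $v_m,\dots,v_1,0,e_1,\dots,e_m,\infty$, and $[0,e_1]$ is a $y$-edge. Its *neck set* is
$$
K=[c_{n-1},c_n]\cup[c_{n-3},c_{n-2}]\cup\dots
$$
The last interval in this union is $[0,c_1]$ if $n$ is odd and $[c_1,c_2]$ if $n$ is even. The points $e_1,\dots,e_m,\infty$ are called the *poles*.

Let $A_y^K$ be the closure of $A_y\setminus K$. Let $B^K$ be the matrix $M^{A_x}+M^{A_y^K}$, restricted to the poles. We write $B^\emptyset$ for the same matrix with $A_y$ in place of $A_y^K$. By Proposition 1(i), the entries of $B^K$ increase with $K$. In particular, they exceed those of $B^\emptyset$. Define
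$$
Q=\sup\{B^K(\alpha):\alpha_\infty=1\},\qquad \Lambda=\frac{Q}{\operatorname{cap}K}.\tag{2}
$$
Lemma 1, with $E$ the set of poles, shows that $Q>0$. The functional $\Lambda$ is invariant under scaling of the configuration.

Let $P^K$ be the submatrix of $B^K$ that belongs to $e_1,\dots,e_m$. We call the configuration *admissible* if $P^K$ is negative definite. This is an open condition, and it is equivalent to $Q<\infty$. Indeed, if $\gamma\ge0$ is a nonzero vector with $\gamma_\infty=0$ and $B^K(\gamma)\ge0$, then
$$
B^K(\delta_\infty+s\gamma)\to\infty\quad\text{as }s\to\infty,\tag{3}
$$
where $\delta_\infty$ is the unit vector at $\infty$.

For an admissible configuration, the supremum in (2) is attained at a unique $\alpha$, and
$$
(B^K\alpha)_{e_i}=0\quad(1\le i\le m),\qquad (B^K\alpha)_\infty=Q.\tag{4}
$$
Replacing the weights by their absolute values does not decrease $B^K$, so $\alpha\ge0$. Then (4) implies $\alpha>0$. With these weights, put
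$$
x=\sum\alpha_eU^{A_x}_e,\qquad y=\sum\alpha_eU_e^{A_y^K},\qquad h=\sqrt{Q/2}\;\Gamma_K .\tag{5}
$$
These functions are nonnegative. Away from the poles, they vanish precisely on $A_x$, $A_y^K$ and $K$, respectively.

**Theorem 1 (Weierstrass-type representation).** *Suppose that an admissible $(m,n)$-configuration is a critical point of $\Lambda$. Then $X=(x,y,h)$ is a conformal minimal immersion of $\mathbb H$. By reflection in the coordinate planes, it extends to a proper minimal immersion of a connected orientable surface of genus $2m+n-1$. This surface has finite total curvature, $2m$ planar ends and two catenoidal ends.*

*Proof.* Each of $\partial x$, $\partial y$, $\partial h$ is real or imaginary on each boundary arc, so its square is a rational function. We show that
$$
H=(\partial x)^2+(\partial y)^2+(\partial h)^2
$$
vanishes. At the points $0$, $v_j$ and $c_j$, it has at most simple poles. At $e_i$, the expansion (1) gives
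$$
(\partial x)^2=\pm\frac{\alpha_{e_i}^2}{4(z-e_i)^3}-\frac{\alpha_{e_i}\beta_{e_i}(x)}{2(z-e_i)^2}+O\Big(\frac1{z-e_i}\Big).
$$
The same holds for $y$, with the opposite sign in the first term. By (4), $H$ has at most a simple pole at $e_i$ as well. At infinity,
$$
(\partial x)^2+(\partial y)^2=-\frac{Q}{2z^2}+O(z^{-3}),\qquad(\partial h)^2=\frac Q{2z^2}+O(z^{-3}),
$$
so $H=O(z^{-3})$.

Since $\alpha$ is a maximizer, $Q$ may be differentiated with $\alpha$ held fixed. For $p$ among the $v_j$, $c_j$, $e_i$, Proposition 1(iii) gives
$$
\frac{\partial\log\Lambda}{\partial p}=-\frac2Q\operatorname{Res}_pH .
$$
At a critical point, $H$ therefore has at most one pole, a simple one at $0$. Its decay at infinity forces $H=0$. Thus $X$ is conformal and harmonic.

The points $v_j,0,c_j,e_i,\infty$ divide $\widehat{\mathbb R}$ into $V=2m+n+2$ arcs. Exactly one coordinate vanishes on each arc, and the other two satisfy the Neumann condition there. On adjacent arcs, different coordinates vanish.

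Take eight copies of $\overline{\mathbb H}$, one for each octant, and glue them along these arcs as the reflections prescribe. Four copies meet at each corner, where $t$ is a local coordinate. The result is a connected compact Riemann surface with Euler characteristic $8-4V+2V$. Its genus is $2m+n-1$. By Schwarz reflection, $X$ extends to a conformal harmonic map on this surface, punctured at the $2m+2$ points over the poles.

The map has no branch points. In $\mathbb H$ we have $\partial h\neq0$. On the arcs and at the corners that are not poles, the Hopf lemma shows that a coordinate which vanishes there has nonzero differential.

At each puncture, $x$ and $y$ have simple poles in $t$, with equal weights. So $X$ is proper and complete, and the Gauss map is meromorphic on the compact surface. The height is bounded at the $2m$ punctures over the $e_i$ and grows logarithmically at the two punctures over $\infty$. ∎

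## 4. Existence of minimizers

We minimize $\Lambda$ by induction on $n$. First, the domain of the functional is not empty.

**Lemma 2.** *Admissible $(m,n)$-configurations exist for all $m,n\ge1$.*

*Proof.* Consider the colored polygon with vertices $-1,0,1,\infty$. We claim that $B_{11}<0$. We may assume that $[0,1]$ is a $y$-edge. Let $x=U_1^{A_x}$ and $y=U_1^{A_y}$.

Let $w$ be the harmonic function on $\mathbb H$ such that $y-iw$ is holomorphic and $w=0$ on $(1,\infty)$. It is constant on the $x$-edges and satisfies the Neumann condition on the $y$-edges. By the Hopf lemma for $y$, it increases from left to right along the $y$-edges. Hence $w>0$ on $[-1,0]$. In the coordinate $t=\sqrt{1-z}$,
$$
w=\operatorname{Re}\big(t^{-1}-\beta_1(y)t+\dots\big).
$$
So $w-x$ is bounded, and it is positive by the maximum principle. Its coefficient $-\beta_1(y)-\beta_1(x)$ is positive, as claimed.

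Now take $e_i=L^i$ and $v_i=-L^i$, and let $L\to\infty$. After rescaling by $e_i$, the polygon converges to the quadrilateral above, with one of its two colorings. By Proposition 1(ii), $e_iB^\emptyset_{e_ie_i}$ converges to a negative number.

For either color, $\sqrt{e_i}\,U_{e_i}(e_iz)$ converges to a function that vanishes at $0$ and $\infty$. By the maximum principle, $\sqrt{e_i}\,U_{e_i}$ then tends to zero uniformly on $e_j/2<|z|<2e_j$ for $j\ne i$. Hence $\sqrt{e_ie_j}\,B^\emptyset_{e_ie_j}\to0$.

Thus $P^\emptyset$ is negative definite for large $L$. Fix such an $L$ and let all $c_j$ tend to $0$. Then $P^K\to P^\emptyset$ by Proposition 1(ii). ∎

**Lemma 3.** *Consider a sequence of $(m,n)$-configurations for which $\Lambda$ converges to a finite limit $\lambda$. Then there is an admissible $(m,n')$-configuration with $1\le n'\le n$ and $\Lambda\le\lambda$.*

*Proof.* Scale so that $\operatorname{cap}K=1$. Then $Q$ is bounded. Since $K\subset[0,e_1]$, we have $e_1\ge4$. We pass to subsequences freely. The letter $c$ denotes positive constants that do not depend on the member of the sequence.

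**1. The vertices stay bounded and the poles stay apart.** Apply Lemma 1 with $E$ the set of poles. Then $\gamma_\infty=1$,
$$
\gamma_{e_i}^2=\prod_{j=0}^m(e_i-v_j)\Big/\prod_{1\le l\le m,\ l\ne i}|e_i-e_l|,
$$
and $Q\ge B^K(\gamma)\ge B^\emptyset(\gamma)$. For the edge $[e_m,\infty]$, Lemma 1 and Proposition 1(iv) give
$$
Q\ge2\gamma_{e_m}\sqrt{\frac{e_m-e_{m-1}}{e_m-v_m}}\ge2e_m .
$$
For the last inequality, cancel the factor $e_m-v_m$ and use $e_m-v_j\ge e_m\ge e_m-e_l$. So the $e_i$ are bounded. It follows that $\gamma_{e_i}^2\ge c\,(1+|v_m|)$ for all $i$.

Suppose $m\ge2$. Let $[e_i,e_{i+1}]$ be the shortest of the edges with $1\le i<m$, and let $d$ be its length. The adjacent edges have length at least $\min(d,4)$, and $d$ is bounded. So the lower bound in Proposition 1(iv) is at least $c/d$, and Lemma 1 gives
$$
Q\ge c\,(1+|v_m|)/d .
$$
Hence $v_m$ is bounded and $d$ is bounded away from zero.

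Suppose $m=1$. We may assume that $e_1$ and the $c_j$ converge. Since $\operatorname{cap}K=1$, not all intervals of $K$ shrink to points. So $K$ eventually contains a fixed interval $K'\subset(0,\lim e_1)$. Then
$$
Q\ge B^{K'}(\gamma)\ge B^\emptyset(\gamma)+\gamma_{e_1}^2\Big(M_{e_1e_1}^{A_y^{K'}}-M^{A_y}_{e_1e_1}\Big).
$$
If $v_1\to-\infty$, the bracket has a positive limit by Proposition 1(i) and (ii), while $\gamma_{e_1}\to\infty$ and $B^\emptyset(\gamma)\ge0$. So $v_1$ is bounded in this case too.

From now on, all points of the configuration converge.

**2. The points $v_m,\dots,v_1,0$ stay apart.** Otherwise, the colored polygons converge to a colored polygon with $2N\le2m$ vertices. The poles are still vertices, and $B^\emptyset$ converges to the form $B$ of the limit, restricted to the poles.

Apply Lemma 1 to the limit, with $E\subset\{e_1,\dots,e_m\}$. We get a nonzero vector $\gamma\ge0$ with $\gamma_\infty=0$ and $B(\gamma)\ge0$. As in (3), $B(\delta_\infty+s\gamma)\to\infty$. But for each $s\ge0$,
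$$
B(\delta_\infty+s\gamma)=\lim B^\emptyset(\delta_\infty+s\gamma)\le\lambda ,
$$
a contradiction.

**3. The neck set converges.** Remove from $K$ the intervals that shrink to points. The remaining set $\widetilde K$ converges to a slit set $K_*$ of capacity $1$.

Suppose that $K_*$ contains $\lim e_1$. Then there is an $\ell>0$ such that, for every small $\delta>0$, the set $A_y^K$ is eventually disjoint from
$$
(e_1-\ell,\,e_1-\delta)\cup(e_1,\,e_1+\ell).
$$
Let $A$ be the complement of these two intervals, so that $M^{A_y^K}_{e_1e_1}\ge M^A_{e_1e_1}$. Move $e_1$ to $0$ and rescale by $\delta$. As $\delta\to0$, the set $A$ converges to $[-1,0]$ and an isolated point. For this slit, $U_0=\operatorname{Re}\sqrt{(z+1)/z}$ has coefficient $1/2$. Hence $\delta M^A_{e_1e_1}\to1/2$. Since $M^{A_x}_{e_1e_1}$ is bounded, $B^K_{e_1e_1}$ is eventually positive. This contradicts admissibility.

Thus $K_*$ is the neck set of an $(m,n')$-configuration with $1\le n'\le n$, whose vertices are the limit vertices. By Proposition 1(ii), $B^{\widetilde K}\to B^{K_*}$. For $\alpha\ge0$ with $\alpha_\infty=1$, we have $B^{\widetilde K}(\alpha)\le B^K(\alpha)\le Q$. Therefore $B^{K_*}(\alpha)\le\lambda$. The supremum in (2) can be taken over nonnegative weights, so the limit configuration is admissible and has $\Lambda\le\lambda$. ∎

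A minimizing sequence can therefore only lose some of the points $c_j$. The next lemma shows that it is better to keep them.

**Lemma 4.** *For every admissible $(m,n)$-configuration, there is an admissible $(m,n+1)$-configuration with a smaller value of $\Lambda$.*

*Proof.* Insert a new point $\varepsilon$ between $0$ and $c_1$. This does not affect $A_x$.

If $n$ is even, $K$ gains the interval $[0,\varepsilon]$, and one endpoint of $A_y^K$ moves from $0$ to $\varepsilon$. By Proposition 1(iii), the configuration stays admissible and $Q$ changes by $O(\varepsilon)$. By Proposition 1(v), $\operatorname{cap}K$ increases by at least $c/|\log\varepsilon|$.

If $n$ is odd, $A_y^K$ gains the interval $[0,\varepsilon]$, and one endpoint of $K$ moves from $0$ to $\varepsilon$. Now $\operatorname{cap}K$ changes by $O(\varepsilon)$. All entries of $B^K$ decrease, and $B^K_{\infty\infty}$ decreases by at least $c/|\log\varepsilon|$. So $Q$ decreases by at least this amount.

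In both cases, $\Lambda$ decreases when $\varepsilon$ is small. ∎

**Theorem 2.** *For all $m,n\ge1$, the functional $\Lambda$ attains its minimum over the $(m,n)$-configurations at an admissible configuration.*

*Proof.* Fix $m$. The infimum $\Lambda_n$ is finite by Lemma 2. Suppose that $\Lambda_1,\dots,\Lambda_{n-1}$ are attained. By Lemma 4, $\Lambda_n<\Lambda_{n'}$ for $1\le n'<n$. So Lemma 3, applied to a minimizing sequence, yields a configuration with $n'=n$. ∎

## 5. Embeddedness

In this section, $X=(x,y,h)$ is the immersion (5) of a critical point of $\Lambda$. We show that the distance $r=\sqrt{x^2+y^2}$ from the vertical axis increases along each level set of $h$. The first step is to show that the necks are arranged in the right order.

**Lemma 5.** *On the interval $(0,e_1)$, the function $x$ has positive derivative.*

*Proof.* The derivative is positive near $0$, because $\beta_0(x)>0$. Suppose that it has a zero, and let $a$ be the first one. Let $\Phi$ be the holomorphic function on $\mathbb H$ with real part $x$ that is real on $(0,e_1)$. It extends analytically across the $y$-edges of the colored polygon.

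Near $a$, the set $\operatorname{Im}\Phi=0$ consists of at least three rays in $\overline{\mathbb H}$, along which $x$ alternately decreases and increases. It decreases along the ray that points to the left. So it increases along the next ray, which enters $\mathbb H$.

Follow this ray along $\operatorname{Im}\Phi=0$. At each critical point of $\Phi$, choose a branch in $\overline{\mathbb H}$ on which $x$ increases. The path is simple. It does not meet $A_x$, because $x\ge x(a)>0$. Near a pole, $|\Phi|$ is large, so on the path $x$ is large there. Hence the path can be continued until $x\to\infty$, and it then converges to a pole.

The path does not return to $(0,e_1)$. Otherwise it would enclose, together with a real segment, a domain on whose boundary $\operatorname{Im}\Phi=0$. It does not converge to $e_1$ either, since near $e_1$ the set $\operatorname{Im}\Phi=0$ is just the interval to the left of $e_1$.

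Let $q$ be the first point of the path in $(e_1,\infty]$, and let $\sigma$ be the part from $a$ to $q$. The curve $\sigma\cup[a,q]$ bounds a Jordan domain $S\subset\mathbb H$. Let $e_1,\dots,e_l$ be the poles in $(a,q)$. Map $S$ conformally onto a half-plane. The map is analytic across $(a,q)$.

We make $S$ a colored polygon by keeping the colors on $(e_1,q)$ and treating $\sigma\cup[a,e_1]$ as part of a $y$-edge. If $l$ is even, its vertices are $e_1,\dots,e_l$. If $l$ is odd, then $q$ is the next pole, at the end of an $x$-edge, and it is one more vertex. In both cases, at least half of the vertices are among $e_1,\dots,e_l$.

Let $\widetilde B$ be the form of this polygon, restricted to $e_1,\dots,e_l$. Let $\tilde\alpha>0$ be the common weights of $x$ and $y$ at these points in the new coordinate. Let $\tilde x,\tilde y$ be the functions of the new polygon with these weights and no other poles. We compare them with $x$ and $y$.

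- The function $x$ vanishes on the new $x$-edges. It satisfies the Neumann condition on the new $y$-edges, because $\operatorname{Im}\Phi=0$ on $\sigma\cup[a,e_1)$. The only exceptional point is $q$, near which $x\ge0$. So $x\ge\tilde x$ by the maximum principle.
- The function $y$ satisfies the Neumann condition on the new $x$-edges. It is nonnegative on the new $y$-edges and positive on $\sigma\cap\mathbb H$. So $y>\tilde y$.

Near each $e_i$, both differences are bounded and vanish on the corresponding slit. By the Hopf lemma and (4),
$$
(\widetilde B\tilde\alpha)_{e_i}<\beta_{e_i}(x)+\beta_{e_i}(y)=0\qquad(1\le i\le l).
$$
So $\widetilde B$ is negative definite. This contradicts Lemma 1, applied with $E\subset\{e_1,\dots,e_l\}$. ∎

We recall the shape of $h$. As a logarithmic potential of a positive measure on $K$, it increases strictly with $\operatorname{Im}z$ in $\mathbb H$. On the real axis, $h'<0$ to the left of $K$ and $h'>0$ to the right of $K$. Each bounded gap of $K$ contains one critical point $\tau$, with $h''(\tau)<0$. There are no other critical points.

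Let a dot denote the derivative along the level curves of $h$ given by $\dot z=-i/\partial h$. In $\mathbb H$ and along $K$, this vector has positive real part. Define
$$
G=e^{\omega+i\theta}=-i\,\frac{\partial x+i\,\partial y}{\partial h}.
$$
Conformality gives $1/G=-i(\partial x-i\,\partial y)/\partial h$. So $\log G$ is holomorphic on $\mathbb H$, and
$$
\dot x+i\dot y=e^{i\theta}\cosh\omega,\qquad |\partial x|^2+|\partial y|^2=|\partial h|^2\cosh2\omega .\tag{6}
$$
Thus $\theta$ is the direction of the horizontal curves of the surface. The horizontal part of the unit normal is $(-\sin\theta,\cos\theta)/\cosh\omega$.

**Lemma 6.** *The branch of $\theta$ can be chosen so that $-\pi/2<\theta<\pi$ in $\mathbb H$ and $|\theta|<\pi/2$ on the interior of $K$.*

*Proof.* At a real point outside $K$, the vector $\dot z$ points into $\mathbb H$ if $h'<0$ and out of $\mathbb H$ if $h'>0$. The boundary conditions and the Hopf lemma give the following values of $\theta$ modulo $2\pi$:

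| | on $A_x$ | on $A_y^K$ |
|---|---|---|
| $h'<0$ | $0$ | $\pi/2$ |
| $h'>0$ | $\pi$ | $-\pi/2$ |

On the interior of $K$ we have $\cos\theta>0$ by Lemma 5.

The function $G$ is algebraic. So near each boundary point $p$ it is asymptotic to a multiple of a power $(z-p)^\mu$, or $z^\mu$ if $p=\infty$. The second equation in (6) determines $|\mu|$:

- $|\mu|=1/2$ at $v_1,\dots,v_m$, at $\infty$, and at $0$ if $n$ is even;
- $|\mu|=3/2$ at $e_1,\dots,e_m$;
- $|\mu|=1$ at the critical points $\tau$;
- $\mu=0$ at all other points, including the endpoints of $K$.

Hence $\theta$ is bounded, and its boundary values jump by $\pm\pi|\mu|$ at $p$.

Choose $\theta=0$ on $(v_1,0)$. Move to the left, through $\infty$, and on to $e_1$. At each vertex, only one sign of the jump is compatible with the table. So $\theta$ takes the values $0$ and $\pi/2$ on the negative axis, and the values $-\pi/2$ and $\pi$ on $(e_1,\infty)$.

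Now move to the right from $(v_1,0)$. Along $(0,e_1)$ we have $\cos\theta\ge0$. Near a point $\tau$,
$$
\dot x=\operatorname{Im}\frac{\partial x}{\partial h},\qquad \frac{\partial x}{\partial h}\sim\frac{x'(\tau)}{h''(\tau)(z-\tau)} .
$$
By Lemma 5, $\dot x>0$ directly above $\tau$. So the jump at $\tau$ leads from $-\pi/2$ through $0$ to $\pi/2$, and $\theta$ stays in $[-\pi/2,\pi/2]$ along $(0,e_1)$.

All boundary values therefore lie in $[-\pi/2,\pi]$. The maximum principle completes the proof. ∎

The next lemma uses the fact that the surface lies in a quadrant. Wherever $r$ might decrease, this confines $\theta$ to an interval of length $\pi/2$, and a translation then provides a positive Jacobi field.

**Lemma 7.** *We have $\dot r>0$ in $\mathbb H$ and on the interior of $K$.*

*Proof.* Let $\Omega$ be the union of the two open half-planes and the interior of $K$. Extend $X$ to $\Omega$ by reflection in the horizontal mirror. Then $x$, $y$ and $\theta$ are even, $h$ and $\omega$ are odd, and $x,y>0$ in $\Omega$. Put
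$$
R=x\cos\theta+y\sin\theta,\qquad\text{so that}\quad r\dot r=R\cosh\omega .
$$
The functions
$$
u=\frac R{\cosh\omega},\qquad u_0=\frac{\cos(\theta-\theta_0)}{\cosh\omega}
$$
are the normal components of the rotation about the vertical axis and of a horizontal translation. So both satisfy the Jacobi equation of the minimal surface.

We first show that $\liminf R\ge0$ at every boundary point of $\Omega$. By symmetry, it is enough to approach from $\mathbb H$.

- On $A_x$ and $A_y^K$, at points where $\theta$ is continuous, $R\to0$ by the table.
- At $v_j$, and at $0$ if $n$ is even, $x$ and $y$ tend to zero.
- At a point $\tau$, we have $y\to0$ and $\liminf\cos\theta\ge0$.
- At $e_i$, let $\delta=|z-e_i|$. By (1), $r^2=\alpha_{e_i}^2/\delta+O(1)$, and the error has gradient $O(1/\delta)$. Also $\dot z=-i/h'(e_i)+O(\delta)$. Hence
$$
2r\dot r=\frac{\alpha_{e_i}^2\operatorname{Im}z}{h'(e_i)\,\delta^3}+O(1/\delta).
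$$
The first term is nonnegative and $\cosh\omega\ge c\,\delta^{-3/2}$. So $R\ge-O(\delta^{1/2})$.
- At $\infty$, we have $r^2=|z|+O(1)$, and the error has gradient $O(1/|z|)$. Also $\dot z=-iz\sqrt{2/Q}+O(1)$. Hence $r\dot r=O(1)$, while $\cosh\omega\to\infty$.

Now suppose that $D$ is a component of $\{R<0\}$ in $\Omega$. Since $x,y>0$, the angle $\theta$ takes no value in $[0,\pi/2]$ on $D$. By Lemma 6, $\theta(D)$ lies in $(-\pi/2,0)$ or in $(\pi/2,\pi)$. Let $\theta_0$ be the midpoint of that interval. Then $\cos(\theta-\theta_0)\ge1/\sqrt2$ on $D$. The quotient
$$
f=\frac u{u_0}=\frac{R}{\cos(\theta-\theta_0)}
$$
satisfies $\operatorname{div}(u_0^2\nabla f)=0$. It is negative in $D$ and tends to zero at the boundary of $D$. This contradicts the maximum principle.

So $u\ge0$, and by the Jacobi equation $u$ is superharmonic. It is positive at the points where $0\le\theta\le\pi/2$. Such points exist, because $\theta$ has both $0$ and $\pi$ among its boundary values. Hence $u>0$ throughout $\Omega$. ∎

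**Theorem 3.** *The minimal surface of Theorem 1 is embedded.*

*Proof.* Let $b\ge0$, and consider the level set $h=b$ in $\overline{\mathbb H}$ with the poles removed. Since $h$ increases with $\operatorname{Im}z$, this set is a graph over $\{\xi\in\mathbb R:h(\xi)\le b\}$, possibly without its right endpoint. So it consists of finitely many arcs, ordered from left to right.

Along each arc, $r$ increases strictly by Lemma 7. The right endpoint of one arc and the left endpoint of the next lie in the closure of one gap of $K$. There $y=0$ and $r=x$, which increases by Lemma 5. So $r$ is injective on the level set, and $X$ is injective on $\overline{\mathbb H}$ with the poles removed.

This piece lies in the closed positive octant. It meets each mirror exactly along the arcs that are glued by the reflection in that mirror. Hence the extended immersion is injective. It is proper, so it is an embedding. ∎

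## 6. The surfaces

Given an even number $k\ge4$ and $g\ge k-2$, put
$$
m=\frac{k-2}2,\qquad n=g-k+3 .
$$
Then $m,n\ge1$. The minimizer of Theorem 2 lies in the open set of admissible configurations, so it is a critical point. Theorems 1 and 3 apply to it and give our main result.

**Theorem 4.** *Let $k\ge4$ be even and let $g\ge k-2$. There exists a complete, properly embedded minimal surface in $\mathbb R^3$ of finite total curvature with genus $g$ and $k$ ends. It is symmetric in three mutually orthogonal planes. Its top and bottom ends are catenoidal, and the other ends are planar.*

**Examples.** The surface meets the horizontal mirror in $n$ closed curves. These are the waists of $n$ necks, which are lined up along the $x$-axis. One neck surrounds the vertical axis if $n$ is odd. Increasing $n$ by one adds a handle and keeps the number of ends.

For $m=1$, we obtain embedded surfaces with four ends of every genus $g\ge2$. The first of them has the genus and the ends of Wohlgemuth's surface of genus two [Woh]. We do not prove that minimizers are unique.

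**Remark.** The horizontal mirror is the reason for the parity condition. With an odd number of ends, the reflection would map the middle end to itself, and that end would be flat. Without the mirror, the part of the surface in a quadrant is no longer a disk once it contains a row of necks. The argument of Section 4 does not cover that situation.

## Appendix. Proof of Proposition 1

The slit sphere is one sheet of the hyperelliptic surface branched at the endpoints of $A$. Our functions extend to this surface by odd reflection. The form $\partial U_e^A\,dz$ is the abelian differential with a prescribed double pole and purely imaginary periods. It exists, is unique, and depends smoothly on the endpoints. The same holds for the differential of the third kind $\partial\Gamma_K\,dz$.

Let $u=\operatorname{Re}\Phi$ and $w=\operatorname{Re}\Psi$ be harmonic on the hyperelliptic surface, with poles at endpoints. Suppose that $\Phi$ and $\Psi$ have odd Laurent series in $t$ with real coefficients there. Green's formula gives
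$$
\sum_e\operatorname{Res}_{t=0}\Psi\,d\Phi=0 .\tag{7}
$$

**(i)** With $u=U_e$ and $w=U_f$, equation (7) reads $M_{ef}-M_{fe}=0$. The inequalities follow from the Hopf lemma, applied to $U_e^A$ and to the positive bounded function $U_e^A-U_e^{A'}$.

**(ii)** The set $A_\nu$ contains an arc of fixed size that ends at $e_\nu$. Comparison with the function of this arc shows that $U^{A_\nu}_{e_\nu}$ is uniformly bounded away from $e$, and that its difference from $\operatorname{Re}t^{-1}$ is uniformly bounded above near $e$. Since the function is positive, the maximum principle in a small $t$-disk also bounds this difference from below.

Any subsequential limit is harmonic off $A$, because isolated points are removable. It has weight $1$ at $e$ and vanishes on $A$, except possibly at finitely many points near which it is bounded. So the limit is $U^A_e$. After subtracting the pole, the convergence is uniform in a $t$-disk at $f$, and the coefficients converge.

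The same argument applies to $\Gamma_{K_\nu}$ if some interval does not shrink to a point. If all intervals shrink, the capacities tend to zero, since a finite set has neighborhoods of arbitrarily small capacity.

**(iii)** Apply (7) with $w=\partial u/\partial p$. Write $\beta_{e,p}$ for the derivative of $\beta_e(u)$ with respect to $p$. At an endpoint $e\ne p$ we have $\Psi=\beta_{e,p}\,t+O(t^3)$, and the residue is $-\alpha_e\beta_{e,p}$. At $p$ we have $\Psi=-\Phi'+\beta_{p,p}\,t+O(t^3)$, and the residue is
$$
-\alpha_p\beta_{p,p}-2\operatorname{Res}_{z=p}(\Phi')^2 .
$$
Since $\alpha^TM\alpha=\sum\alpha_e\beta_e(u)$, the first formula follows.

For $u=\Gamma_K$, the function $w$ has the value $-\partial\log\operatorname{cap}K/\partial p$ at infinity. In Green's formula, each of the two points over $\infty$ contributes $\partial\log\operatorname{cap}K/\partial p$, and $p$ contributes $-2\operatorname{Res}_p(\partial\Gamma_K)^2$. This gives the second formula.

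**(iv)** Both sides transform in the same way under real Möbius transformations, so we may assume $e'<e<f<f'$. By (i), we may also assume that the complement of $A$ is $(e',e)\cup(f,f')$. Put $d=e-e'$, $a=f-e$ and $d'=f'-f$. With the branch that is positive on $(e',e)$,
$$
\operatorname{Re}\sqrt{-\frac{(z-e')(z-f')}{(z-e)(z-f)}}=\gamma_eU_e-\gamma_fU_f,
$$
where
$$
\gamma_e^2=\frac{d(a+d')}a,\qquad\gamma_f^2=\frac{d'(a+d)}a .
$$
Comparing coefficients at $e$ gives
$$
\gamma_eM_{ee}-\gamma_fM_{ef}=\frac{\gamma_e}2\Big(-\frac1d+\frac1{a+d'}-\frac1a\Big).
$$
For the slit set whose complement is $(e',e)$ alone, $U_e=\operatorname{Re}\sqrt{(z-e')/(d(e-z))}$ has coefficient $-1/(2d)$. So $M_{ee}\ge-1/(2d)$ by (i), and
$$
M_{ef}\ge\frac{\gamma_e}{\gamma_f}\cdot\frac{d'}{2a(a+d')}=\frac1{2a}\sqrt{\frac{dd'}{(a+d)(a+d')}} .
$$

**(v)** Let $\Gamma(z,s)$ be the Green function of $\widehat{\mathbb C}\setminus A$, and put
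$$
V_\varepsilon(z)=\frac1\varepsilon\int_0^\varepsilon\Gamma(z,s)\,ds .
$$
On $[0,\varepsilon]$ we have $V_\varepsilon\le|\log\varepsilon|+O(1)$, while $U_e^A$ is bounded below by a positive constant. The maximum principle gives
$$
U^A_e-U_e^{A\cup[0,\varepsilon]}\ge\frac{c\,V_\varepsilon}{|\log\varepsilon|}.
$$
Since $\beta_e(V_\varepsilon)\to\beta_e(\Gamma(\cdot,0))>0$, the first inequality follows. For the second, apply the same estimate to $\Gamma_K-\Gamma_{K\cup[0,\varepsilon]}$ and evaluate at $\infty$. ∎
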